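# Concordance does not imply isotopy for positive scalar curvature in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n=4m+1\ge5$ we construct a closed manifold with two metrics of positive scalar curvature that are concordant but not isotopic, even up to diffeomorphism. We deduce a negative answer to the question of Carlotto and Li on minimal concordance. The metrics are distinguished by a mod 2 count of almost flat toral necks.

## 1. Introduction

Two metrics of positive scalar curvature (psc) on a closed manifold $M$ are *isotopic* if a path of psc metrics joins them. They are *concordant* if they are the boundary values of a psc metric on $M\times[0,1]$ that is a product near the boundary. Isotopy implies concordance [GL]. Whether the converse holds is a long-standing problem [RS]. Carlotto and Li recall it, and pose its analogue for minimal boundary, in [CL, §3].

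The following was known.

- In dimensions 2 and 3 the space of psc metrics is empty or contractible [RS, BK].
- In dimension 4 the converse fails, by Ruberman's Seiberg–Witten argument [Ru]. Gauge theory has recently shown that even the space of psc metrics on $S^4$ is disconnected [KPT].
- In dimensions $n\ge5$, Walsh proved the converse for surgery concordances on simply connected manifolds [Wa]. Botvinnik proposed that it always holds up to pseudoisotopy ([Bo] and its erratum). To my knowledge no counterexample was known in any dimension $n\geq 5$. The usual index invariants cannot give one, being concordance invariants.

**Theorem A.** *Let $n=4m+1\ge5$. There is a closed connected oriented $n$-manifold $M$, with finite fundamental group and spin universal cover, carrying concordant psc metrics $g_0,g_1$ such that $g_1$ is not isotopic to $f^*g_0$ for any diffeomorphism $f$.*

**Theorem B.** *The complement of a ball in $M$ carries two psc metrics with product boundary that are PSC min-concordant in the sense of [CL], but are not isotopic through psc metrics with mean-convex boundary.*

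The simply connected case and the other dimensions $n\geq 6$ are not settled here.

**Method.** The fundamental group contains a large abelian subgroup $A$. We look for *necks*: regions of the cover whose quotient by $A$ resembles a flat cylinder $T^{2m}\times T^{2m}\times\mathbb R$. The rest of the group leaves only one shape parameter $\phi$, which compares the sizes of the two tori. We prove that while $\phi$ is bounded, a neck cannot end, close up, or gradually lose its flatness. Hence the number of sign changes of $\phi$, modulo 2, is an isotopy invariant. We then construct an odd metric that bounds a psc manifold.

Scalar curvature gives no control of Riemannian distances [LNN], so necks are defined through heat kernels and spinors. The example uses negative-mass bubbles of the kind found in [Wi, BrH].

We use three standard results.

**(S1)** Consider a surgery of codimension $k\ge3$, equivariant under a finite group. An invariant psc metric is isotopic, through invariant psc metrics, to one that is the product of a round and a torpedo metric on the surgery tubes $S^p\times D^k$. Exchanging these for $D^{p+1}\times S^{k-1}$ along a product collar gives an invariant psc metric. See [GL, Ga, EF]. The construction uses only the normal exponential map, linear interpolation and radial functions, so it is equivariant, as in [Ha, §2].

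**(S2)** The trace of a non-equivariant surgery of this kind has a psc metric, a product near the boundary, which restricts to the old and new metrics [Ga, Wa].

**(S3)** Psc metrics can be glued along isometric boundaries whose mean curvatures have positive sum, with changes only near the seam. The inclusion of doubling psc metrics into mean-convex psc metrics is a weak homotopy equivalence [BH].

## 2. Almost parallel spinor frames

Let $X$ be a closed spin $n$-manifold with scalar curvature $R\ge0$ and Dirac operator $D$. Put $P_s=e^{s\Delta}$ and $Q_s=e^{-sD^2}$, with kernels $p_s$ and $q_s$. The Lichnerowicz formula gives $\|\nabla\psi\|\le\|D\psi\|\le\sqrt n\|\nabla\psi\|$ and the Feynman–Kac formula
$$Q_s\psi(y)=\mathbb E_y[\mathcal T_s\psi(W_s)].\tag{2.1}$$
Here $W$ is Brownian motion with generator $\Delta$, and $\mathcal T_s$ is $e^{-\frac14\int R}$ times parallel transport back to $y$. In particular $|q_s|\le p_s$. Moreover
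$$|D^lQ_s\psi|^2\le(nl/2s)^l\,P_s|\psi|^2,\tag{2.2}$$
$$2\int_0^sP_r|\nabla\psi|^2dr\le P_s|\psi|^2-|\psi|^2+2\int_0^sP_r(|\psi||D^2\psi|)\,dr.\tag{2.3}$$
Inequality (2.3) is the integrated Bochner formula. Inequality (2.2) follows by iterating the reverse Poincaré argument of [BGL]:
$$P_s|\psi|^2\ge2\int_0^sP_{s-r}|\nabla Q_r\psi|^2dr\ge\frac2n\int_0^sP_{s-r}|DQ_r\psi|^2dr\ge\frac{2s}n|DQ_s\psi|^2.$$

Let $\mathrm{tv}_s(x,y)=\frac12\|p_s(x,\cdot)-p_s(y,\cdot)\|_{L^1}$. The *heat distance* is
$$d(x,y)=\inf\{r:\mathrm{tv}_{r^2}(x,y)<\operatorname{erf}(1/4)\}.$$
Note that $\operatorname{erf}(1/4)<1/3$. On $\mathbb R^n$, $d$ is the Euclidean distance. All balls $B(x,r)$ refer to $d$, and $|B|$ denotes Riemannian volume.

Let $\mathbb S$ be the spinor module, with Clifford generators $\gamma_a$. A *frame* $\Psi$ is a section of $\mathrm{Hom}(\mathbb S,SX)$. It is *contractive* if its operator norm is at most 1 everywhere. Let $\mathcal P$ be the parallel subbundle of unitary maps satisfying $\Psi\gamma_a=e_a\cdot\Psi$ for some orthonormal basis $e$. It is a principal $\mathrm{Spin}^c(n)$-bundle. Put $\delta(\Psi)=\operatorname{dist}(\Psi,\mathcal P)$.

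A point $x$ is *$\epsilon$-regular* if some contractive frame has $\|D\Psi\|_\infty<\epsilon$ and $\delta(\Psi)(x)<\epsilon$.

**Sequences.** We consider sequences of such manifolds, take limits along a fixed free ultrafilter, and suppress the index. Thus points and functions are sequences, and "bounded" means uniformly bounded. A bounded function has a limit value at each point. A sequence of probability measures defines a countably additive measure on the set of points, whose integrals of bounded functions are the limits of the integrals [Lo]. A limit statement valid for every sequence chosen from given sets holds uniformly on those sets. We use this fact and diagonal arguments freely.

A point is *regular* if it is $\epsilon$-regular with $\epsilon\to0$. Its *leaf* $Z$ is the set of regular points at bounded heat distance from it.

**Theorem 2.1.** *Let $x$ be regular, with frame $\Psi$. There is a closed subgroup $K'\subset\mathbb R^n$ and a surjection $Z\to F=\mathbb R^n/K'$ with the following properties.*

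*(a) For $y\in Z$, the measure $p_s(y,\cdot)$ is carried by $Z$ and projects to the heat kernel of $F$. On $Z$, the functions $\mathrm{tv}_s$ and $d$ are those of $F$, and $\delta(\Psi)\to0$.*

*(b) If $f$ is bounded, then $u=P_sf$ descends to a smooth function on $F$, whose derivatives are represented by bounded functions $\partial_au$. If $\Delta u$ is also bounded, the mean of $|du\cdot\Psi-\Psi\sum\gamma_a\partial_au|^2$ on each ball $B(y,r)$, $y\in Z$, tends to $0$.*

*(c) For $y,y'\in Z$, the ball $B(y',r')$ has a subset of volume at least $c|B(y,r)|$ on which $\delta(\Psi)\to0$. If $F=\mathbb R^n$, then $c>0$ depends only on $r$, $r'$ and a bound for $d(y,y')$.*

*(d) Any other frame exhibiting a point of $Z$ as regular equals, on $Z$, $\Psi$ times a constant element of $\mathrm{Spin}^c(n)$. A spin isometry preserving $Z$ acts on $F$ by an affine isometry whose linear part is its action on the frame.*

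*Proof.* By (2.2), $\|Q_s\Psi-\Psi\|_\infty\le C\sqrt s\|D\Psi\|_\infty\to0$. Replacing $\Psi$ by $Q_1\Psi$, we may assume $\|D^2\Psi\|_\infty\to0$. Let $\mathcal X$ be the set of points where $\delta(\Psi)\to0$.

*Step 1: the two heat flows agree.* Let $y\in\mathcal X$. The contractions $\mathcal T_s\Psi(W_s)$ have an almost unitary mean. Hence $\mathbb E_y|\mathcal T_s\Psi(W_s)-\Psi(y)|^2\to0$, uniformly for bounded $s$. Since $\mathcal P$ is parallel, $p_s(y,\cdot)$ is carried by $\mathcal X$, and for bounded matrix-valued $f$,
$$Q_s(\Psi f)=\Psi P_sf\quad\text{on }\mathcal X.\tag{2.4}$$
By (2.3), $\int_0^sP_r|\nabla\Psi|^2(y)\,dr\to0$. By (2.2) and (2.4), the limit measure $p_s(y,\cdot)$ is locally Lipschitz in $s>0$ for the total variation norm, uniformly in $y$.

*Step 2: tightness.* Fix $y\in\mathcal X$ and $0<s<T$. Conditioned on $z=W_T$, the process $W_r$ has generator $\Delta+2\nabla\log p$, where $p=p_{T-r}(\cdot,z)$. Take a column $\psi$ of $\Psi$ and put $k=q_{T-r}(\cdot,z)\psi(z)$ and $\varphi=k/p$. Then $|\varphi|\le1$ and
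$$(\partial_r+\Delta+2\nabla\log p)|\varphi|^2\ge2|\nabla\varphi|^2.$$
The initial expectation of $|\varphi|^2$ is at least $|Q_T\psi(y)|^2\to1$. So $\mathbb E\int_0^s|\nabla\varphi|^2dr\to0$, and $|\varphi|\ge\frac12$ along the path with probability tending to 1. On that event, the identity $Dk/p=\nabla\log p\cdot\varphi+D\varphi$ gives
$$|\nabla\log p|\le2|Dk|/p+2\sqrt n\,|\nabla\varphi|.$$
The dual form of (2.2) is $\int|Dk|^2p^{-1}dz\le C/(T-r)$. Hence $J=\int_0^s|\nabla\log p|^2dr$ satisfies $\lim\mathbb P(J>b)\le Cb^{-1}\log\frac T{T-s}$.

By Itô's formula, the logarithm of the ratio $p_{T-s}(W_s,W_T)/p_T(y,W_T)$ is $J$ plus a martingale of quadratic variation $2J$. In the limit this ratio is therefore almost surely finite, and tends to 1 in probability as $s\to0$. With $\mathrm{tv}_*=\sum_{l\geq1}2^{-l}\mathrm{tv}_{1/l}$, the second property and Step 1 give
$$\lim_{s\to0}\ \sup_{y\in\mathcal X}\int\mathrm{tv}_*(y,z)\,p_s(y,dz)=0.\tag{2.5}$$

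Given $\eta>0$, use (2.5) to choose $s$ near $T$ so that $\mathrm{tv}_*(W_s,W_T)<\eta$ with probability $>1-\eta$. Then choose $C$ bounding the ratio with probability $>1-\eta$. With probability at least $1-4\eta$, the point $W_s$ gives the intersection of these events conditional probability at least $\frac12$. The $\eta$-ball for $\mathrm{tv}_*$ about such a point has $p_T(y,\cdot)$-measure at least $1/(2C)$. So finitely many $3\eta$-balls carry all but $5\eta$ of $p_T(y,\cdot)$. Thus this measure is carried by a $\mathrm{tv}_*$-separable set.

*Step 3: derivations.* Let $\mathcal B$ be the Banach algebra of restrictions to $\mathcal X$ of bounded real functions, and let $\mathcal E=\bigcup_{s>0}P_s\mathcal B$. For $u=P_sf$ put $\mathcal Du=\Psi^*DQ_s(\Psi f)$. By (2.2) and (2.4), this matrix has entries in $\mathcal E\otimes\mathbb C$. It equals $\lim_{r\to0}\Psi^*DQ_r(\Psi u)$, so it depends only on $u$. The operator $\mathcal D$ commutes with $P_r$, and $\mathcal D^2P_sf=-\partial_sP_sf$.

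The element $u$ has a representative $\tilde u$ with bounded Laplacian: apply $(1-\Delta)^{-1}$ to a representative of $u+\mathcal D^2u$. For any such $\tilde u$, the frame $\Xi=\tilde u\Psi-Q_s(\Psi f)$ is bounded, vanishes on $\mathcal X$, and satisfies $|D^2\Xi|\le C+2|d\tilde u||\nabla\Psi|$. Applying the scalar version of (2.3) to $\tilde u$, and (2.3) to $\Xi$, we get
$$\int_0^TP_r|d\tilde u\cdot\Psi-\Psi\mathcal Du|^2(y)\,dr\to0\qquad(y\in\mathcal X).\tag{2.6}$$
So $\mathcal Du$ lies almost everywhere in the real span of the $\gamma_a$. It does so everywhere, since $P_r\mathcal Du\to\mathcal Du$ as $r\to0$.

Write $\mathcal D=\sum\gamma_a\partial_a$. As $\mathcal D^2$ is scalar, the $\partial_a$ commute, and $\sum\partial_a^2P_sf=\partial_sP_sf$. For a polynomial $\mathsf p$ and $u_\nu\in\mathcal E$, apply $DQ_r$ to $\mathsf p(\tilde u)\Psi$ and use (2.6). First after integration in $r$, and then by continuity, we obtain
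$$\partial_aP_r\,\mathsf p(u)=P_r\Big(\sum_\nu\frac{\partial\mathsf p}{\partial u_\nu}(u)\,\partial_au_\nu\Big).\tag{2.7}$$

*Step 4: translations.* By (2.2), $\|\partial^\alpha P_sf\|\le(C|\alpha|/s)^{|\alpha|/2}\|f\|$. Thus the series $U_w=\exp(w\cdot\partial)$ defines an action of $\mathbb R^n$ on $\mathcal E$. By (2.7), $U_wP_r\mathsf p(u)=P_r\mathsf p(U_wu)$. Hence
$$|P_rU_wu|^{2l}\le P_r\big((U_wu)^{2l}\big)\le C(w,r)\|u\|^{2l}$$
for all $l$, and so $\|U_wu\|\le\|u\|$.

Let $\mathsf g_s$ be the Euclidean heat kernel. Uniqueness for bounded solutions of the heat equation gives $P_s=\int\mathsf g_s(w)U_w\,dw$ on $\mathcal E$. Apply this to $P_r\mathsf p(u)$ and let $r\to0$, using (2.5):
$$P_s\mathsf p(u)(y)=\int\mathsf p(U_wu(y))\,\mathsf g_s(w)\,dw.\tag{2.8}$$

*Step 5: the leaf.* Regard points of $\mathcal X$ as functionals on $\mathcal E$. The distance $\mathrm{tv}_*$ extends to bounded functionals, and $\mathbb R^n$ acts on them with continuous orbits. The image of $\mathcal X$ is closed, by a diagonal argument. On a separable set of functionals, countably many elements of $\mathcal E$ generate the Borel sets. Step 2 and (2.8) therefore show that $p_s(y,\cdot)$ projects to the image of $\mathsf g_s$ under the orbit map of $y$. In particular that orbit lies in the image of $\mathcal X$.

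Let $F$ be the orbit of $x$, and $Z_0\subset\mathcal X$ its preimage. Projection to $F$ does not increase total variation. The reverse inequality holds because every $P_rf$, $r>0$, descends to $F$. This proves (a) for $Z_0$.

Suppose $y\in Z$ is regular with frame $\Psi'$. The heat kernels of $x$ and $y$ overlap, so $Z_0$ meets the corresponding set $Z_0'$ of $y$. By (2.4), $\Psi'^*\Psi$ is a bounded harmonic function on the flat quotient of $Z'_0$. It is thus a constant, which lies in $\mathrm{Spin}^c(n)$. So $y\in\mathcal X$, and then $y\in Z_0$. This proves $Z=Z_0$ and (d).

*Step 6: volumes.* Let $B'=B(y',r')\cap\{\delta(\Psi)\le\epsilon\}$, with $\epsilon\to0$ slowly enough. By (a), $\int_0^1P_s1_{B'}\,ds$ exceeds some $3c>0$ on a set of $p_{r^2}(y,\cdot)$-measure greater than $2/3$. Hence $\int_{r^2}^{r^2+1}P_s1_{B'}\,ds\ge c$ on all of $B(y,r)$. By symmetry of the heat kernel,
$$c\int_{B(y,r)}f\le\int_{B'}\int_0^{r^2+1}P_sf\,ds\qquad(f\ge0).$$
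Taking $f=1$ gives (c), and (2.6) gives (b). ∎

Define
$$u_x=\int_1^2P_s1_{B(x,1)}\,ds.$$
Both $u_x$ and $\Delta u_x$ are bounded by 1. If $x$ is regular, the argument of Step 6 shows that each unit ball about a point of its leaf lies in $\{u_x>c\}$ for some $c>0$.

**Corollary 2.2.** *Given $c,\eta>0$ there is $\epsilon>0$ with the following property. In any such manifold, if $x,y$ are $\epsilon$-regular and $u_x(y)\ge c$, then $p_1(x,\{z:\mathrm{tv}_1(y,z)<\eta\})\ge\epsilon$.*

*Proof.* Take counterexamples with $\epsilon\to0$. The leaf of $y$ meets $B(x,1)$, so it is the leaf of $x$. By Theorem 2.1(a), the set in question has positive limiting measure, a contradiction. ∎

## 3. Chains of cylinder points

### 3.1 The group

Let $V=V_1\oplus V_2=\mathbb C^m\oplus\mathbb C^m$ and $\Lambda=\Lambda_1\oplus\Lambda_2=\mathbb Z[\mathrm i]^{2m}$, with standard real basis $\lambda_1,\dots,\lambda_{4m}$. For even $N$ put
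$$\varpi=N+\mathrm i,\qquad K=\varpi\Lambda,\qquad A=\Lambda/K.$$
The group $A$ has odd order and acts on $V/K$ by translations.

Let $G_0$ be the group of monomial $m\times m$ matrices with nonzero entries in $\{\pm1,\pm\mathrm i\}$, acting diagonally on $V$. With $v_0=\frac12(1+\mathrm i)\varpi(1,\dots,1)$, define involutions of $V/K$ by
$$\beta(v_1,v_2)=(v_1+v_0,-v_2+v_0),\qquad\sigma(v_1,v_2)=(v_2,v_1).$$
Both commute with $G_0$, and $\sigma\beta\sigma=-\beta$. Put
$$G=G_0\times\langle\beta\rangle,\qquad\Gamma_0=A\rtimes G,\qquad\Gamma=\Gamma_0\rtimes\langle\sigma\rangle.$$
The order of $\Gamma/A$ is independent of $N$. The group $G$ acts faithfully on each of $V_1/\Lambda_1$ and $V_2/\Lambda_2$. The inner products invariant under its linear parts form the family $\mathcal H$ of
$$h_{r,\phi}=r^2\big(e^{-2\phi}|dv_1|^2+e^{2\phi}|dv_2|^2\big).$$

Let $\Pi=\Gamma$ or $\Pi=\Gamma\times(\Gamma/A)$. The second case is needed only for Theorem B. An *admissible manifold* is a closed oriented psc $n$-manifold $X$ with an orientation-preserving isometric $\Pi$-action, such that $A$ acts freely. We also require a spin structure on $Y=X/A$ whose isomorphism class is $\Pi$-invariant.

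In Sections 3 and 4 we consider a sequence of admissible manifolds with $N\to\infty$. We fix characters $\chi$ of $A$, real linear forms $\xi$ on $V$, and numbers $\ell$, such that
$$\chi^2=e^{2\mathrm i\xi}\text{ on }\Lambda,\qquad\ell\to\infty,\qquad\ell|\xi|\to0.$$
Spinors and frames are $\chi$-equivariant, also in the definition of regularity. "Invariant" means $A$-invariant, and $\|\cdot\|$ is the $L^2(Y)$ norm.

A regular point $x$ is a *cylinder point* if:

- its leaf has $F=\mathbb R^n$;
- the stabilizer of the leaf in $A$ is $\Lambda$, acting as a lattice of translations in a hyperplane;
- $d(x,Agx)$ is bounded for all $g\in G$.

Then $F=(V\times\mathbb R,\,h_x+dt^2)$ with $h_x\in\mathcal H$. We call $t$ the *height*. An element of $\Pi$ that preserves the leaf preserves the orientations of $F$ and $V$, and has bounded order modulo $A$. It therefore preserves heights.

For compact $\mathcal K\subset\mathcal H$, fix $L\ge10$ larger than ten times the diameters of the tori $(V/\Lambda,h)$, $h\in\mathcal K$. Fix $\eta$ smaller than $10^{-5}$ times their systoles. With $|a|_h$ the quotient norm on $A$, consider the condition
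$$\big|\min(d(x,ax),L)-\min(|a|_h,L)\big|<\eta\ \ (a\in A),\qquad d(x,Agx)<L\ \ (g\in G).\tag{C}$$

**Lemma 3.1.** *Let $x$ be regular and satisfy (C) for some $h\in\mathcal K$. Suppose its leaf contains infinitely many points with pairwise $d(y,Ay')\ge1/3$. Then $x$ is a cylinder point, and the lengths of the $\lambda_l$ for $h_x$ and $h$ differ by at most $\eta$.*

*Proof.* The stabilizer $\Lambda'$ of the leaf in $A$ acts by translations, by Theorem 2.1(d). By (C) it acts faithfully and discretely, and contains $\Lambda\cong\mathbb Z^{n-1}$. Since $F/\Lambda'$ is noncompact, $F=\mathbb R^n$ and $\Lambda'$ lies in the span of $\Lambda$. The induced metric is $G$-invariant, and (C) gives the stated lengths. If $\Lambda'\ne\Lambda$, some $a\in\Lambda'\setminus\Lambda$ has displacement less than $L/2$. Then $|a|_h<L$ by (C), so $a\in\Lambda$, a contradiction. ∎

### 3.2 Coordinates along a chain

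A *chain* is a finite string $(x_i)$, of possibly unbounded length, with the following property for every choice of index $i$. The point $x_i$ is a cylinder point with $h_{x_i}$ in a fixed compact set $\mathcal K$, and $x_{i\pm1}$ (where defined) are the two points at distance 1 on the line through $x_i$ normal to $V$.

A chain is *embedded* if $d(x_i,Ax_{i'})\to\infty$ whenever $|i-i'|\to\infty$. It is *closed* if its length tends to infinity, the same condition holds for the cyclic distance of indices, and a translate of its first point lies just ahead of its last point on the same leaf. A non-embedded chain gives a closed one. Indeed, prolong it by boundedly many steps, take a shortest substring of length at least $10L$ that returns within distance $L$ of its initial $A$-orbit, and trim the overlap. The single irregular step of a closed chain affects none of the estimates.

Let $(x_i)$ be embedded or closed. Call the points $o=ax_i$, $a\in A$, *centres*. For small $c>0$ put
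$$B_i=B(x_i,1),\qquad C_i=\{u_{x_i}>c\}\supset B_i\cup B_{i\pm1},\qquad w=\sum_o(1+|du_o|^2)\,1_{\{u_o>c\}}.$$
The unit balls about centres have bounded overlap, because intersecting balls have centres on one leaf at bounded distance. So $\sum_o u_o$ is bounded, and the sets $\{u_o>c\}$ have bounded overlap. Also $|C_i|\le|B_i|/c$.

**Lemma 3.2.** *If $f$ is invariant and $f_i$ is its mean on $B_i$, then*
$$\sum_i|B_i|\,|f_{i+1}-f_i|^2+\sum_i\int_{C_i}(1+|du_{x_i}|^2)\,|f-f_i|^2\le C\|df\|^2.\tag{3.1}$$

*Proof.* Put $k=p_1+\int_1^2p_s\,ds$ and $\mathfrak h(y)=\int k(y,z)|f(y)-f(z)|^2dz$. By the spectral theorem, $\int_Y\mathfrak h\le C\|df\|^2$.

For $y,y'\in B_i$, the kernels $p_1(y,\cdot)$ and $p_1(y',\cdot)$ share mass at least $1/3$. So $|f(y)-f(y')|^2\le6(\mathfrak h(y)+\mathfrak h(y'))$. For $z\in C_i$ we have $\int_{B_i}k(y,z)\,dy>c$. Comparing $f(z)$ with $f(y)$ against this weight gives $\int_{C_i}|f-f_i|^2\le C\int_{B_i}\mathfrak h$.

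For $u=u_{x_i}$, integrating $(u-c)_+\varphi^2\Delta u$ by parts gives $\int_{C_i}|du|^2\varphi^2\le C\int_{C_i}(\varphi^2+|d\varphi|^2)$. Take $\varphi=|f-f_i|$ and sum over $i$. The first sum in (3.1) is controlled by the second. ∎

On a Euclidean leaf, $u_o$ is a smooth function, with negative derivative, of the squared distance to $o$. Differences of squared distances are affine. So near each centre, the affine coordinates that assign to $ax_i$ the position $(a,i)\in V/K\times\mathbb R$ are smooth functions of boundedly many $u_o$. The same holds for a partition of unity subordinate to balls about the centres. These functions can be chosen equivariantly, with bounds depending only on $\mathcal K$. Fix $c$ so small that they involve only the values $u_o>2c$.

Let $\Omega$ be the set of $\epsilon_1$-regular points with $w>0$. By Corollary 2.2, if $\epsilon_1=\epsilon_1(\mathcal K)$ is small, then at each point of $\Omega$ all the $u_o$ take nearly the same values as at some leaf point. Evaluating the expressions above on $X$ and patching them gives a smooth equivariant map
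$$\Phi=(\theta,t):\Omega\to V/K\times\mathbb R,$$
which restricts to the affine coordinates on each leaf. Since $\max_ou_o>2c$ on $\Omega$, the set $\Omega$ is open and closed among the $\epsilon_1$-regular points.

For an embedded chain, these statements hold after discarding a bounded number of indices at each end, which we do tacitly. For a closed chain, $\Phi$ changes by a constant on going once around.

### 3.3 Extending a chain

For a frame $\Psi$, let $\rho$ be a fixed cutoff function of $\delta(\Psi)$, equal to 1 for $\delta\le\epsilon_1/4$ and to 0 for $\delta\ge\epsilon_1/3$. On its support let $\Psi^\circ$ be the nearest point of $\mathcal P$, and let $e$ be the associated invariant orthonormal frame. There,
$$|d\rho|+|\nabla\Psi^\circ|+|\nabla e|\le C|\nabla\Psi|.$$

A cylinder point $x$ has *energy at most $\Theta$* if there is an $H^1$ frame with $\ell\|\nabla\Psi\|^2\le\Theta|B(x,1)|$ such that $\delta(\Psi)\to0$ in the mean on $B(x,1)$.

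**Lemma 3.3.** *Let $x$ be a cylinder point. Suppose $\ell\|\nabla\Psi\|^2\le\Theta|B(x,1)|$ and $\delta(\Psi)$ has mean at most $\epsilon_1/5$ on $B(x,1)$. Then $\hat\Psi=Q_{\sqrt\ell}(\rho\Psi^\circ)$ is contractive, and*
$$\|D\hat\Psi\|_\infty\le C\ell^{-1/4},\qquad\|D\hat\Psi\|\le C\|\nabla\Psi\|.$$
*On each set $\{u_x>c'\}$, outside a subset of volume $o(|B(x,1)|)$, we have $\rho=1$ and $|\hat\Psi-\Psi^\circ|<\ell^{-2/9}$. Every point of $F$ is represented by a point with $\delta(\hat\Psi)<\ell^{-2/9}$.*

*Proof.* The two bounds follow from (2.2) and the spectral theorem. Lemma 3.2, applied to $\delta(\Psi)$ and the one-point chain $x$, gives the claim about $\rho$. Also $\|\hat\Psi-\rho\Psi^\circ\|^2\le C\sqrt\ell\,\|\nabla\Psi\|^2$. Now use Chebyshev's inequality, noting that $4/9<1/2$, and then Theorem 2.1(c). ∎

We prolong strings by the following *rule*. Given $x_{i-1}$ and $x_i$, choose an $\ell^{-2/9}$-regular point $y=x_{i+1}$ minimizing, up to $1/\ell$,
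$$|d(x_i,y)-1|+\sum_l|d(\lambda_lx_i,y)-d((-\lambda_l)x_i,y)|+(1-d(x_{i-1},y))_+.$$
If Lemma 3.3 applies at the last point of a chain, the rule produces the next point of a chain.

**Proposition 3.4.** *For every $\mathcal K$ and $\Theta$ there is $\kappa>0$ with the following property. Start with a chain $x_0,x_1,\dots$ such that $h_{x_0}\in\mathcal K$ and $x_0$ has energy at most $\Theta$, and prolong it by the rule. Then either $(x_i)_{i\le\kappa\ell}$ is an embedded chain, or an initial segment of it is a non-embedded chain. In both cases the points of the chain have bounded energy.*

*Proof.* By Lemma 3.3 we may assume that the frame $\Psi$ at $x_0$ is contractive with $\|D\Psi\|_\infty\to0$. Let $\mathcal K'$ be a compact neighbourhood of $\mathcal K$, and let $c$ and $\epsilon_1$ refer to a slightly larger compact set. Suppose $i_*\le\kappa\ell$ is the first index at which one of the following fails.

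1. $x_i$ satisfies (C) for some $h\in\mathcal K'$, $d(x_{i-1},x_i)<2$, and $d(x_i,Ax_{i'})>1/2$ for $i'<i$.
2. The mean of $\delta(\Psi)$ on $B_i$ is at most $\epsilon_1/5$.
3. $b^{-1}\le|B_i|/|B_0|\le b$, where $b$ is a constant chosen below.

Every $x_i$ with $i<i_*$ is a cylinder point. If $i$ is bounded, it lies on the leaf of $x_0$. Otherwise its predecessors supply the separated points required by Lemma 3.1. Lemma 3.3 applies at each such $x_i$, so $(x_i)_{i\le i_*}$ is a chain of bounded energy. Assume it is embedded. We show that conditions 1–3 hold at $i_*$.

By (3.1), the part of $C_i$ where $\delta(\hat\Psi)\ge\epsilon_1$ has measure $o(|B_0|)$, even with the weight $1+|du_{x_i}|^2$. The rest lies in $\Omega$, and hence in a heat ball of bounded radius. By Theorem 2.1(b), $|du_{x_i}|^2$ is therefore uniformly integrable on $C_i$. The chain rule gives
$$\int_{C_i\cap\{\rho>0\}}|d\Phi(e_a)-\mathsf A_{i,a}|^2=o(|B_0|),\tag{3.2}$$
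where the constant vectors $\mathsf A_{i,a}$ tend to an orthonormal basis for $h_{x_i}+dt^2$. Let $\nu_{i,a}$ be their $t$-components.

For $f$ with compact support in $\Omega/A$ and in the domain of $e$, integration by parts gives
$$\begin{aligned}\int e_af&=-\int f\operatorname{div}e_a,\\ \int(e_af)\,d\Phi(e_b)-(e_bf)\,d\Phi(e_a)&=-\int f\,d\Phi\big([e_a,e_b]+(\operatorname{div}e_a)e_b-(\operatorname{div}e_b)e_a\big).\end{aligned}\tag{3.3}$$
Let $\varsigma\ge0$ be a bump function whose integer translates sum to 1. Put $v_i=\int_{\Omega/A}\rho\,\varsigma(t-i)$. This is comparable to $|B_i|$, with constants depending only on $\mathcal K'$.

Take $f=\rho\,\varphi(t)$, where $\varphi$ has compact support and $\varphi'=\varsigma(t-i)-\varsigma(t-i')$. The terms of (3.3) containing $d\rho$ or $\nabla e$ are at most $C(|i-i'||B_0|)^{1/2}\|\nabla\Psi\|$. By (3.2), the other terms are, up to $o(|B_0|)$, the differences between $i$ and $i'$ of $v\nu_a$ and of $v(\nu_a\mathsf A_b-\nu_b\mathsf A_a)$. These quantities determine $v$ and $\mathsf A$, because $dt$ is a unit covector orthogonal to $d\theta$. Thus
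$$\frac{|v_i-v_{i'}|}{|B_0|}+|\mathsf A_i-\mathsf A_{i'}|\le C\sqrt{|i-i'|/\ell}+o(1).\tag{3.4}$$
By (3.1), the means of $\delta(\Psi)$ obey the same bound. Choosing first $b$ large and then $\kappa$ small, we obtain conditions 1–3 at $i_*$, a contradiction. ∎

### 3.4 The large-scale limit

Consider an embedded or closed chain of bounded energy, with length comparable to $\ell$. Divide lengths and $\Phi$ by $\ell$, and divide the original measure by $\ell|B_0|$. The weight $w$ is left unchanged. Then $t$ ranges over an open interval or a circle $I$. Proposition 3.4 covers the chain by finitely many pieces, each with a frame for which $\|\nabla\Psi\|$ is bounded.

By (3.4), on each piece $v_i/|B_0|$ and $\mathsf A_i$ converge to continuous functions $v(t)$ and $\mathsf A(t)$. The image of the measure under $t$ converges to $v\,dt$. Invariant functions converge *strongly* to $\bar f$ if $f-\bar f(t)\to0$ in $L^2(\Omega/A)$ over compact subintervals. They converge *weakly* if they are bounded in $L^2$ and their integrals against all $\rho\,\varphi(t)$, $\varphi\in C_c^\infty$, converge. For spinors we use components in the frame $\Psi^\circ$.

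**Proposition 3.5.** *The frames $\mathsf A(t)$ are orthonormal for a metric $\bar g=h_t+dt^2$ on $V\times I$, with $h\in H^1_{\rm loc}(I,\mathcal H)$ and $v=\mathrm{const}\cdot\sqrt{\det h_t}$. For $V$-invariant spinors of $\bar g$, twisted by a flat line bundle on $I$, the following hold.*

*(a) A spinor $\psi$ bounded in $H^1(Y)$ has a strong limit $\bar\psi\in H^1_{\rm loc}$, and $\nabla\psi\rightharpoonup\nabla\bar\psi$.*

*(b) Every compactly supported $\bar\psi\in H^1$ is such a limit, with $\|\psi\|\to\|\bar\psi\|$.*

*Proof.* Work on one piece. By (3.1), $\int_{\{\rho<1\}}w\to0$. Also by (3.1), invariant functions bounded in $H^1$ converge strongly to continuous limits, and their means on the $B_i$ converge uniformly. By (3.2), $d\Phi(e_a)\to\mathsf A_a$ strongly. The form $d\rho$ is bounded in $L^2$ and its support in $\Omega$ has vanishing measure, so it pairs to zero with strongly convergent sequences.

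The structure functions of $e$ have weak limits. Insert $f=\rho\,\varphi(t)$ in (3.3) and pass to the limit. We find that $v,\mathsf A\in H^1$, that $\operatorname{div}e_a\rightharpoonup(v\nu_a)'/v$, and that the limiting structure functions are those of
$$[\mathsf A_a,\mathsf A_b]=\nu_a\mathsf A_b'-\nu_b\mathsf A_a'.$$
By Koszul's formula, the connection coefficients of $e$ converge weakly to those of $\mathsf A$. Comparing divergences gives the formula for $v$. The first identity in (3.3) now shows that $e_af\rightharpoonup\nu_a\bar f'$ for invariant $f$ bounded in $H^1\cap L^\infty$.

An element of $\mathcal P$ is a unit complex number times a spin frame. Let $\zeta$ be the square of this number for $\Psi^\circ$. Then
$$\nabla\Psi^\circ=\Psi^\circ\big(\omega+\tfrac{\mathrm i}2d\arg\zeta\big),\tag{3.5}$$
where $\omega$ is the spin connection form of $e$. The function $\zeta$ is $\chi^2$-equivariant, so $\zeta e^{-2\mathrm i\ell\xi(\theta)}$ is invariant. After multiplication by $\rho\,\varphi(t)$ it is bounded in $H^1$. Since $\ell|\xi|\to0$, the weak limit of $d\arg\zeta$ is a multiple of $dt$. This defines the flat line bundle.

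For (a), note that $|\psi|$ converges strongly to a continuous function. Truncating $\psi$ at a higher level changes it only on a set of vanishing measure in the piece, and so changes no limit. For bounded $\psi$, the function $\rho\Psi^{\circ*}\psi$ is bounded in $H^1$, and (3.5) gives the claim. Applying this to the cut-off frames of overlapping pieces glues the limits.

For (b), use sums of sections $\rho\Psi^\circ f(t)$ with $f$ smooth. Their limiting $H^1$ norms are at most $C\|f\|_{H^1}$, so a diagonal argument applies. ∎

Write $f=\sqrt v\,\bar\psi$ in a frame parallel along $I$ with $e_n=\partial_t$. If $\mathrm{II}$ is the second fundamental form of the slices, then
$$\sqrt v\,D\bar\psi=\gamma_nf',\qquad v|\nabla\bar\psi|^2=\big|f'-\tfrac12(\operatorname{tr}\mathrm{II})f\big|^2+\tfrac14|\mathrm{II}|^2|f|^2.\tag{3.6}$$

## 4. Chains neither close nor end

If $\psi$ is bounded in $H^1$, so is $e^{\mathrm i\tau D}\psi$, and it is uniformly Lipschitz in $\tau$ with values in $L^2$. By Proposition 3.5 and (3.6), its limit solves $\partial_\tau f=\mathrm i\gamma_nf'$. Thus the components of $f$ in the eigenspaces $\mathbb S^\pm$ of $\gamma_n$ travel at unit speed in opposite directions.

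If $I$ is a circle or the whole line, this evolution preserves the norm of the limit. So if $\|\psi\|\to\|\bar\psi\|$, no norm is lost at any time. For $\vartheta\in C_c^\infty(\mathbb R)$ put $\psi_\vartheta=\int\vartheta(\tau)e^{\mathrm i\tau D}\psi\,d\tau$. Since $D\psi_\vartheta=\mathrm i\psi_{\vartheta'}$, we obtain
$$\|D\psi_\vartheta\|\to\|D\bar\psi_\vartheta\|.\tag{4.1}$$

**Proposition 4.1.** *There is no closed chain of bounded energy and length $O(\ell)$.*

*Proof.* Replace $\ell$ by the length of the chain. The hypotheses persist, and $I$ is a circle. We define a positive minimal twisted energy and then lower it.

*Step 1: the limit is flat.* There is an eigenspinor $f=e^{\mathrm i\lambda t}f_0$ with $f_0\in\mathbb S^+$. By (4.1), the Lichnerowicz inequality and lower semicontinuity, $\|\nabla\bar\psi\|\le\|D\bar\psi\|$. By (3.6) this forces $\mathrm{II}=0$. So the coordinate frame is parallel, and the holonomy of the limit bundle is scalar.

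*Step 2: removing the holonomy.* Choose a bounded $\mu$ such that $z=e^{2\mathrm i(\ell\xi(\theta)+\mu t)}$ is single-valued on $\Omega$, and put $\alpha=\frac12d\arg z$. Near each centre, $\alpha$ is the differential of a function of boundedly many $u_o$. Multiply these expressions by the partition of unity of §3.2 and sum. This extends $\alpha$ to a smooth 1-form on $Y$, closed on $\Omega$, with
$$|\alpha|^2\le Cw,\qquad|d\alpha|+|d^*\alpha|\le C\ell w.$$
Let $\nabla'=\nabla-\mathrm i\alpha$, with Dirac operator $D'$, and put
$$\mathcal Q(\psi)=\|\nabla'\psi\|^2+\tfrac14\int R|\psi|^2.$$
By (3.1) and the uniform integrability of $w$, the product $\alpha\otimes\psi$ converges strongly, with no mass outside $\Omega$, whenever $\psi$ is bounded in $H^1$. Also $\|\alpha\otimes\psi\|\le C\||\psi|\|_{H^1}$.

The invariant functions $\zeta/z$ trivialize the square of the flat line bundle of the limiting $\nabla'$. So its holonomy is $\pm1$. Changing $\mu$ by $\pi$ divided by the length of the circle, if necessary, we make it $+1$.

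A $\nabla'$-parallel section in $\mathbb S^\pm$ is an eigenspinor with $\|D\bar\psi\|=\|\nabla\bar\psi\|$. Lift it as in (4.1). In
$$\mathcal Q(\psi)=\|D\psi\|^2-2\operatorname{Re}\langle\nabla\psi,\mathrm i\alpha\otimes\psi\rangle+\|\alpha\otimes\psi\|^2$$
each term converges to its limit counterpart, so $\mathcal Q(\psi)\to\|\nabla'\bar\psi\|^2=0$.

Let $E$ be the infimum of $\mathcal Q$ over frames for which $\delta(\Psi)$ has mean at most $\epsilon_1/10$ on $B_0$. We have shown that $E\to0$. For each member of the sequence, $E>0$ because $R>0$.

*Step 3: a near-minimizer supported in $\Omega$.* Take a competitor with $\mathcal Q(\Psi)\le2E$. Projecting pointwise to the operator norm unit ball, we may assume it is contractive.

For this paragraph return to the original units. Let $Q'_T$ be the semigroup of the form $\mathcal Q$, where $T$ is fixed so large that $\|DQ_T\Psi\|_\infty<\epsilon_1$. Its Feynman–Kac formula differs from (2.1) by the phase $e^{-\mathrm i\int\alpha}$. The function $\sum_o(u_o-c)_+^2$ is bounded and has Laplacian at least $2w-C$, so $\int_0^TP_sw\,ds\le C$ everywhere. The bounds on $\alpha$ and $d^*\alpha$ then give $\mathbb E|\int\alpha|\le C/\ell$. Hence $\|Q'_T\Psi-Q_T\Psi\|_\infty\to0$, and all points with $\delta(Q'_T\Psi)<\epsilon_1/2$ are $\epsilon_1$-regular.

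Replace $\Psi$ by $Q'_T\Psi$. By the spectral theorem, this does not increase $\mathcal Q$, and it changes the mean of $\delta$ on $B_0$ by $o(1)$. By (3.1), the means of $\delta$ on all $B_i$ are below $\epsilon_1/5$. Let $\Psi_1$ equal $\rho\Psi^\circ$ on $\Omega$ and zero elsewhere. It is smooth, and $\mathcal Q(\Psi_1)\le CE$.

Outside $\Omega$ we have $\delta\ge\epsilon_1/2$ wherever $w>0$. Applying (3.1) first to $\delta$ and then to $|\psi|$ gives, in rescaled units,
$$\int_{Y\setminus\Omega}w\le C\ell^{-2}E,\qquad\int|d\alpha||\psi|^2\le C\ell^{-1}\big(E\|\psi\|^2+\|\nabla'\psi\|^2\big).$$
The twisted Lichnerowicz formula therefore yields, for every $\psi$,
$$\mathcal Q(\psi)\le2\|D'\psi\|^2+o(E)\|\psi\|^2.\tag{4.2}$$

*Step 4: $D'\Psi_1$ has negligible mean.* Integrals in this step are over $\Omega/A$. The limit of $\Psi_1$ is $\nabla'$-parallel. Hence $d\Phi(e_b)$ and $\zeta/z$, formed with the new $\Psi^\circ$, converge in $L^2(\operatorname{supp}\rho)$ to constants. For any invariant function $f$ converging in this sense to a constant $f_0$,
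$$\int\rho\,e_af=-\int(f-f_0)\operatorname{div}(\rho e_a)=o(\sqrt E).$$
The forms $d\rho$, $\rho\nabla e$ and $\rho\,d(\zeta/z)$ are $O(\sqrt E)$ in $L^2$. So against them, convergent factors can be replaced by their limits at a cost $o(\sqrt E)$.

Taking $f=d\Phi(e_b)$ and antisymmetrizing shows that the structure functions of $e$ have $\rho$-weighted integrals $o(\sqrt E)$. The same then holds for $\omega$. Taking $f=\zeta/z$ gives it for $\frac12d\arg\zeta-\alpha$. Also $\int|d\rho|=o(\sqrt E)$, as the support of $d\rho$ has vanishing measure.

Put $\varphi=D'\Psi_1$. By (3.5), the weak limit $\bar\varphi$ of $\varphi/\sqrt E$ is orthogonal to the $\nabla'$-parallel sections.

*Step 5: lowering the energy.* Fix $\tau>0$ and let $\psi=-(D'-\mathrm i\tau)^{-1}\varphi$. Then
$$\|D'\psi\|\le\|\varphi\|,\qquad\tau\|\psi\|^2\le|\langle\varphi,\psi\rangle|.$$
By (4.2), $\psi/\sqrt E$ is bounded in $H^1$, and its limit satisfies $\|\nabla'\bar\psi\|\le C$ with $C$ independent of $\tau$. Step 4 and the Poincaré inequality on the circle give $|\langle\bar\varphi,\bar\psi\rangle|\le C$. Hence $\tau\|\psi\|^2\le CE$.

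The frame $\Psi_1+\psi$ is a competitor, since $\psi\to0$ in $H^1$. It satisfies $D'(\Psi_1+\psi)=\mathrm i\tau\psi$. By (4.2),
$$E\le\mathcal Q(\Psi_1+\psi)\le C\tau E+o(E).$$
This is impossible for small $\tau$. ∎

**Theorem 4.2.** *A cylinder point $x_0$ of bounded energy has energy tending to zero. For every fixed $T$, the rule produces from it an embedded chain $(x_i)_{|i|\le T\ell}$.*

*Proof.* Choose $x_{\pm1}$ by Lemma 3.3 and apply the rule in both directions. Let $I$ be the union of the intervals $[a,b]\ni0$ for which $(x_i)_{a\ell\le i\le b\ell}$ is a chain of bounded energy. These chains are embedded by Proposition 4.1, and $I$ is open by Proposition 3.4. Proposition 3.5 applies on all of $I$.

Suppose $b=\sup I<\infty$. Start with a compactly supported packet with values in $\mathbb S^+$ or $\mathbb S^-$, constant near its centre. Evolve it by $e^{\mathrm i\tau D}$, forwards or backwards, until its centre reaches $b$. We get a spinor, bounded in $H^1$, for which the chosen component of $f$ is a prescribed constant near $b$. The other component is not yet controlled, since the packet might have been reflected.

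By (3.6), $\int^b|\mathrm{II}|^2dt<\infty$. So $h_t$ and $v$ have nondegenerate limits at $b$, and the limit of each spinor bounded in $H^1$ has a value at $b$. These values form a subspace $U\subset\mathbb S$, which projects onto both $\mathbb S^+$ and $\mathbb S^-$.

We claim that $U=\mathbb S$. Let $g\in G_0$ be multiplication by $\mathrm i$, and let $\hat g$ be its spin lift to $\mathbb S$. If $\psi_1,\psi_2,\psi_3$ are bounded in $H^1\cap L^\infty$, then so is
$$\langle\psi_3,g\psi_2\rangle\,g\psi_1,$$
and it is again $\chi$-equivariant. By Theorem 2.1(d), and because $g$ preserves heights, its limit is $\langle\bar\psi_3,\hat g\bar\psi_2\rangle\,\hat g\bar\psi_1$. By truncation, every element of $U$ comes from such a bounded spinor. Hence either $\hat gU=U$ or $\hat gU\perp U$. In the second case $\hat gU=U^\perp$, since $\dim U\ge\frac12\dim\mathbb S$. In both cases $\hat g^2U=U$.

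Now $\hat g^2$ lifts $-1_V$, so it is a scalar multiple of $\gamma_n$. A $\gamma_n$-invariant subspace that projects onto both eigenspaces is all of $\mathbb S$. This proves the claim.

So there is a frame, bounded in $H^1$, whose limit tends to an element of $\mathcal P$ at $b$. By Lemma 3.3, the points with $t$ near $b$ have uniformly bounded energy. Proposition 3.4 extends the chain from each of them by a uniform amount, hence past $b$. This is a contradiction. The same argument applies at the other end, so $I=\mathbb R$.

Finally, apply (4.1) to packets $f=f_0(t/T)$, where $f_0$ is a convolution of compactly supported functions and is constant near 0. The lifts have $\lim\|D\psi\|^2=O(1/T)$, with any prescribed limiting value at $t=0$. So $x_0$ has energy $O(1/T)$ for every $T$. ∎

## 5. The parity

We now consider single admissible manifolds. Fix $L$ and $\eta$ in (C) for $\mathcal K=\{h_{1,\phi}:|\phi|\le4\}$. Given $\epsilon>0$, a *neck* is a triple $(x,r,\phi)$ with $|\phi|\le4$ such that, after rescaling the metric by $r^{-2}$:

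- **(N1)** For some $\chi$ with $\chi^2=e^{2\mathrm i\xi}$ and $|\xi|\le N^{-1/2}$, a $\chi$-equivariant frame exhibits $x$ as $\epsilon$-regular and has $\|D\Psi\|^2<\epsilon^5|B(x,1)|$.
- **(N2)** Condition (C) holds for $h_{1,\phi}$, and $d(x,\gamma x)>L$ for all $\gamma\in\Pi\setminus\Gamma_0$.
- **(N3)** There are $\epsilon$-regular points $x=y_0,\dots,y_{\lceil1/\epsilon\rceil}$ with $d(y_i,y_{i+1})<4$, and $d(y_i,Ay_{i'})>1/3$ for $i\ne i'$.

A neck is *strong* if all the strict inequalities hold with a factor 2 to spare, with $B(x,1/2)$ in (N1). The group $\Pi$ permutes the necks. The element $\sigma$ reverses the sign of $\phi$, while $\Gamma_0$ and the second factor of $\Pi$ preserve it. For two necks put
$$\varrho(y,y')=\frac{d(y,\Gamma_0y')}{L\min(r_y,r_{y'})}.$$

**Proposition 5.1.** *If $\epsilon$ is small and $N\ge\epsilon^{-20}$, the following holds for every neck $x$ with $|\phi_x|\le3$ in every admissible manifold.*

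*The necks $y$ with $\varrho(x,y)\le1000$ satisfy $|\phi_y-\phi_x|<1/100$. They have heights $t(y)\in\mathbb R$ with $t(x)=0$ and*
$$\big|\varrho(y,y')-|t(y)-t(y')|\big|<1/4.$$
*Every number in $[-900,900]$ is within $1/4$ of the height of a strong neck. Also $\varrho(x,\gamma x)>1000$ for $\gamma\notin\Gamma_0$.*

*Proof.* Take counterexamples with $\epsilon\to0$ and $r_x=1$, and put $\ell=\epsilon^{-5}$. Then $\ell|\xi|\to0$. By Lemma 3.1, $x$ is a cylinder point. By (3.1) and Theorem 2.1(c), $\delta(\Psi)\to0$ in the mean on $B(x,1)$. So $x$ has energy at most 1.

By Theorem 4.2 its energy tends to zero. Since $\ell^{-2/9}=o(\epsilon)$, Lemma 3.3 shows that every point of $F$ has a representative satisfying the strong form of (N1), with the parameters of $h_x$. Theorem 4.2, applied at that point, gives the strong form of (N3).

No $\gamma\notin\Gamma_0$ preserves the leaf. It would preserve heights, so that $d(x,A\gamma x)<L$, contrary to (N2). Hence the strong form of (N2) holds everywhere on the leaf.

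If $\varrho(x,y)\le1000$, then $x$ and a $\Gamma_0$-translate of $y$ are regular at the smaller of their scales and lie on one leaf. By (C), their values of $\log r$ and $\phi$ agree to within $5\cdot10^{-5}$. The height on the leaf, divided by $L$, now has all the stated properties, a contradiction. ∎

Fix such $\epsilon$ and $N$. A *net* is a finite $\Pi$-invariant set of $\Gamma_0$-orbits of necks with $|\phi|\le3$, with pairwise $\varrho\ge8$, such that every neck with $|\phi|\le2$ has $\varrho\le30$ to one of them. A maximal invariant 10-separated set of orbits of strong necks with $|\phi|\le3$ is a net. It is finite because (C) confines the scales of necks to a compact interval.

By Proposition 5.1, each element of a net with $|\phi|\le3/2$ has a nearest element on each side. Join it to both. Label the elements by signs, so that the label is the sign of $\phi$ when $|\phi|\ge1$, and so that labels transform under $\Pi$ as $\phi$ does. This is possible since $\Pi/\Gamma_0$ acts freely on the net. Define
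$$\operatorname{par}(X,g)=\#\{\Pi\text{-orbits of edges whose ends have opposite labels}\}\bmod2.$$

Changing the labels on one orbit with $|\phi|<1$ affects exactly two orbits of edges. So the parity does not depend on the labels.

Given two nets, order their disjoint union locally by height. An element of one net has $\varrho<2$ to at most one element of the other, and such pairs are ordered arbitrarily but equivariantly. This gives a common subdivision of the two graphs over $|\phi|\le5/4$. Subdivision preserves the parity, so it does not depend on the net.

We use the following *comparison principle*. Suppose the regions containing the necks of two admissible manifolds are identified equivariantly. Suppose that strong necks of each are necks of the other, and that the values of $\min(\varrho,2000)$ agree to within $1/4$. By Proposition 5.1, a maximal 10-separated set of strong necks of one is then a net for both, with the same edges. So the parities agree.

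**Theorem 5.2.** *The parity is constant along paths of invariant psc metrics. It is unchanged by an equivariant surgery as in (S1) between admissible manifolds, compatible with the spin structures, provided $A$ permutes the surgery spheres freely.*

*Proof.* For metrics near a given one, the scales of necks stay in a compact interval, and heat distances vary continuously. Applying $Q_s$ for a small fixed $s$ gives the frames of strong necks uniform $C^1$ bounds, at an arbitrarily small loss in their defining inequalities. These frames can then be transferred between nearby metrics. The comparison principle shows that the parity is locally constant.

For a surgery, first perform the isotopy in (S1). The two manifolds then consist of a common compact part, a product collar, and different caps. Stretch the collar to length $T\to\infty$. This is an isotopy of each manifold.

The geometry is uniformly bounded, so the scales of necks are bounded below. They are bounded above because $R\ge R_0>0$ gives $|Q_s\Psi|\le Ce^{-sR_0/4}$. The group $A$ permutes the components of the union of collar and caps freely. So the $A$-displacement of a point tends to infinity with its distance from the common part. By (C), all necks stay at bounded distance from that part, and so do the points in (N3).

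In that region both heat kernels converge to the heat kernel of the manifold with infinite collars. Frames can be cut off along the collar with errors $O(1/T)$ in $\|D\Psi\|_\infty$ and $O(T^{-1/2})$ in $\|D\Psi\|$. The comparison principle applies for large $T$. ∎

## 6. An odd metric that bounds

Here $\Pi=\Gamma$. We take $\epsilon$ small and then $N$ large.

**Proposition 6.1.** *There is a compact connected oriented $(n+1)$-manifold $W$ with a free orientation-preserving $\Gamma$-action and a $\Gamma$-invariant spin structure on $W/A$. It carries an invariant psc metric, a product near the boundary, with $\operatorname{par}(\partial W)=1$.*

*Proof. Step 1: flat necks.* Let $\xi_0$ be $\pi$ times the sum of the $4m$ real coordinates of $V$. Give $V/\Lambda$ the $\Gamma$-invariant spin structure defined by the character $e^{\mathrm i\xi_0}$. Put $\xi(v)=\xi_0(v/\varpi)$, so that $|\xi|\le C/N$.

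As $N$ is even, $e^{\mathrm i\xi}=e^{\mathrm i\xi_0}$ on $K$. Hence $e^{\mathrm i\xi}$ times a constant frame defines a frame on $V/K\times\mathbb R$, equivariant for a character with $\chi^2=e^{2\mathrm i\xi}$. Cut it off over a length $\epsilon^{-6}$. This verifies (N1) and (N3) on the flat cylinders with $|\phi|\le4$, and on any region smoothly close enough to a long piece of one.

*Step 2: a bubble.* The vector $k=\varpi\lambda_1\in K$ is primitive in $\Lambda_1$, and $e^{\mathrm i\xi_0(k)}=-1$. Let $D^2$ be a flat disc of circumference $|k|$, and let $k^\perp\subset V_1$ be the orthogonal complement. Let $\lambda\in\Lambda_1$ act on $D^2\times k^\perp$ by rotation through $2\pi\langle\lambda,k\rangle/|k|^2$ and translation by its projection to $k^\perp$. The quotient $\mathcal F$ is a flat manifold whose boundary is $T_1=V_1/\Lambda_1$, with positive mean curvature. The spin structure and the $A$-covering extend over $\mathcal F$.

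Remove from $T_1\times\mathbb R^{2m+1}$ the product of $T_1$ with a Euclidean ball of radius $r$, and glue in the psc manifold $\mathcal F\times S^{2m}(r)$. For large $r$, the two mean curvatures have positive sum. A small radial superharmonic conformal factor makes the scalar curvature positive on an outer collar, and leaves the metric unchanged beyond it. By (S3) we obtain a *bubble*: a smooth metric that is psc in a bounded open set and equals the flat product outside it.

*Step 3: the model end.* Take $V/\Lambda\times\mathbb R$ with the metric $h_{1,\phi_0}+dy^2$. For large $\phi_0$, the first torus is much smaller than the second. Since $G$ acts faithfully on $V_2/\Lambda_2$, we can insert disjoint scaled bubbles along a free orbit of $G\times\{y\mapsto\pm y\}$ in $V_2/\Lambda_2\times\mathbb R$. Let $\mathcal N$ be the $A$-cover of the result. The spin structure extends uniquely over the bubbles, so it remains invariant.

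We claim that, for large $\phi_0$,
$$d(x,\lambda_{4m}x)>e^{10}\,d(x,\lambda_1x)\quad\text{for all }x\in\mathcal N.\tag{6.1}$$
Rescale so that the first torus has fixed size. The geometry is then bounded independently of $\phi_0$. The Riemannian displacement of $\lambda_{4m}$ tends to infinity, and hence so does its heat displacement.

The image $A_1$ of $\Lambda_1$ in $A$ has bounded displacement, so $\mathrm{tv}_1(x,ax)\le1-c$ for $a\in A_1$. The kernel $p_1(x,\cdot)-p_1(ax,\cdot)$ sums to zero on every $A_1$-orbit. So $P_1$ contracts the maximal oscillation on $A_1$-orbits by the factor $1-c$. Iterating bounds $d(x,\lambda_1x)$ and proves (6.1). Fix such a $\phi_0$.

*Step 4: a closed manifold.* Choose $\tau_0<1$ and a smooth odd nondecreasing function $\phi$ on $[-\tau_0,\tau_0]$, equal to $\phi_0$ near $\tau_0$, with
$$\phi'(\tau)\le(n-1)^{-1/2}(1-\tau^2)^{-1}.$$
This is possible because the integral of the right side over $[0,1)$ diverges. Choose a positive even $u$ with $u''<0$, equal to $\sqrt{1-\tau^2}$ on the support of $\phi'$, and quadratic near $\tau_0$. With $c_n=4(n-1)/(n-2)$,
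$$-c_nu''-(n-1)\phi'^2u>0.\tag{6.2}$$

For small $\kappa>0$ give $V/K\times[-\tau_0/\kappa,\tau_0/\kappa]$ the metric $h_{1,\phi(\kappa t)}+dt^2$. Its scalar curvature is $-(n-1)\kappa^2\phi'^2$. Let $\sigma$ act by the swap together with $t\mapsto-t$. Near the right end insert the bubbles of one half of $\mathcal N$, and near the left end insert their images under $\sigma$. Call the result $H$.

Let $X_0$ be the double of $H$, with reflection $\iota$. Let $\Gamma$ act on $X_0$, with its orientation-reversing elements composed with $\iota$. This action preserves orientation and commutes with $\iota$.

By (6.2), the conformal factor $u(\kappa t)$ gives positive scalar curvature away from the two mirrors. Near a mirror it has the form $c_1+c_2\kappa|y|-c_3\kappa^2y^2$, with all $c_l>0$. We use the bubbles to remove the corner.

On $\mathcal N$ there is an invariant smooth function $b_1$ with $\Delta b_1=c_4R$, $c_4>0$, such that $b_1-|y|$ decays exponentially. To find it, smooth $|y|$ invariantly and choose $c_4$ so that the error has integral zero. Then solve the Poisson equation on this manifold with cylindrical ends; by symmetry the two limiting constants agree. Let $b_2$ be an invariant smooth function equal to $y^2$ outside a compact subset of $\{R>0\}$. Near the mirrors use
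$$u_\kappa=c_1+c_2\kappa b_1-c_3\kappa^2b_2,$$
cutting off $b_1-|y|$ at distance of order $1/\kappa$. There,
$$-c_n\Delta u_\kappa+Ru_\kappa=R\,(u_\kappa-c_nc_2c_4\kappa)+c_nc_3\kappa^2\Delta b_2+O(e^{-c/\kappa}).$$
This is positive for small $\kappa$, because $\Delta b_2\ge1$ outside a compact subset of $\{R>0\}$. Multiplying the metric by $u_\kappa^{4/(n-2)}$ makes $X_0$ admissible and keeps $\iota$ isometric.

*Step 5: its parity.* As $\kappa\to0$, every pointed limit of $X_0$ is, up to scale, either $\mathcal N$ or a flat cylinder over $V/K$. Heat distances converge, since the geometry is uniformly bounded.

Consider the ratio $d(x,\lambda_{4m}x)/d(x,\lambda_1x)$. On a flat cylinder of shape $\phi$ it equals $e^{2\phi}$. At a neck it is within one percent of $e^{2\phi_x}$, by (C). By (6.1), all necks therefore lie in the almost flat parts of the two copies of $H$, with $\phi_x$ close to $\phi(\kappa t)$. Conversely, by Step 1, every point there with $|\phi(\kappa t)|\le3$ is a neck.

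So the graph of a net consists of two paths, exchanged by $\sigma$, each running from $\phi<-1$ to $\phi>1$. Hence $\operatorname{par}(X_0)=1$.

*Step 6: making the action free.* Fixed sets in $H$ avoid the bubbles. An element of $\Gamma_0\setminus A$ acts nontrivially and holomorphically on both tori, so its fixed set has codimension at least 4. An element outside $\Gamma_0$ exchanges the tori and reverses $t$, so its fixed set has codimension at least $2m+1\ge3$.

Take a maximal nontrivial isotropy group. Its fixed set is a neat submanifold, disjoint from those of its other conjugates. Choose an invariant handle decomposition of their union relative to the boundary, and remove neighbourhoods of the cores one orbit at a time. Repeat with the remaining isotropy groups. We end with a connected free $\Gamma$-manifold $H'\subset H$.

Each removal of a neat disc changes the double by a $\Gamma\times\langle\iota\rangle$-equivariant surgery of codimension at least 3. Since $A$ meets every isotropy group trivially, it permutes the surgery spheres freely. All the doubles inherit spin structures from $H/A$. By (S1) and Theorem 5.2, the double $X$ of $H'$ has a $\Gamma\times\langle\iota\rangle$-invariant psc metric $g$ of parity 1.

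*Step 7: the null-bordism.* Put
$$W=(X\times[-1,1])/(\iota,-1).$$
This is $H'\times[-1,1]$ with rounded corners, so it has the required action and spin structure. The metric $g+dt^2$ is psc and is a product near $\partial W=X$. It has cone angle $\pi$ along the fixed hypersurface $\Sigma$ of $\iota$.

Near $\Sigma$ write $g=dr^2+g_r$, with $g_r=g_0+O(r^2)$. Replace $g_r$ by $g_0$ within a small distance $\kappa$ of $\Sigma\times\{0\}$, interpolating up to distance $2\kappa$. This keeps the curvature bounded independently of $\kappa$. Round off the flat cone with nonnegative curvature. The new metrics are uniformly bi-Lipschitz to a fixed one. They have $R\ge-C$, and are unchanged outside a set of volume $O(\kappa^2)$.

Let $0\le f\le4C$ be invariant and smooth, equal to $4C$ on this set, and supported within distance $4\kappa$ of $\Sigma$. Let $\bar f$ be its mean. Solve the Neumann problem $-c_{n+1}\Delta u=f-\bar f$, with $u$ of mean 1. By De Giorgi–Moser estimates, $u\to1$ uniformly as $\kappa\to0$, and the convergence is smooth near $\partial W$. Interpolate $u$ to 1 near $\partial W$. Then $-c_{n+1}\Delta u+Ru>0$, and the conformal change gives the required metric. ∎

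## 7. Proofs of the theorems

The last step is a standard handle argument, going back to Gajer, Hajduk and Stolz. It rests on the following observation.

**(D)** Suppose a bordism $T$ from $M'$ to $M$ is built from $M'$ by handles of codimension at least 3. Then surgery on the doubled cores, innermost first, turns $\bar T\cup_{M'}T$ into $M\times[0,1]$. These are interior surgeries of codimension at least 3. The case $M'=\emptyset$ is allowed.

**Proof of Theorem A.** Take $W$ from Proposition 6.1. By equivariant interior surgeries on circles, framed compatibly with the spin structure, we may assume that $W$ is simply connected. Write $W/\Gamma=W_2\cup_M\bar T$, where $W_2$ is the union of the handles of index at most 2 and $M=\partial W_2$. Then $M$ is connected, $\pi_1M=\Gamma$, and its universal cover is spin. All intermediate level sets lift to hypersurfaces of $W$ and inherit compatible spin structures.

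The manifold $M$ is obtained from round spheres by 0- and 1-surgeries. By (S1) and (S2), this gives a psc metric $g_0$ that extends over $W_2$. Freely permuted spheres contain no necks, so the lift of $g_0$ has parity 0 by Theorem 5.2.

The bordism $T$ is built from $\partial W/\Gamma$ by handles of codimension at least 3. This gives a second psc metric $g_1$ on $M$, whose lift has parity 1. It extends to a psc metric on $(W/\Gamma)\cup T=W_2\cup\bar T\cup T$, and hence over $W_2$ by (D).

Thus $\bar W_2\sqcup W_2$ is a psc bordism from $g_0$ to $g_1$. Applying (D) with $M'=\emptyset$ turns it into a concordance. By Theorem 5.2, the two metrics are not isotopic.

Finally, a diffeomorphism $f$ only changes the deck action by an automorphism of $\Gamma$. The quotient of the simply connected spin manifold $W$ by any subgroup of odd order has a unique spin structure. So the computation for $g_0$ applies to the changed action, and $f^*g_0$ also has parity 0. ∎

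**Proof of Theorem B.** Form the connected sum of $(M,g_l)$, $l=0,1$, with a torpedo disc. This gives metrics $g_l'$ with product boundary on the complement of a ball in $M$.

Take the disjoint union of the concordance with the product of the disc and an interval. Attach the traces of the two connected sums and apply (D). The result is a concordance from $g_0'$ to $g_1'$ that is a product near the lateral boundary. In particular it is a PSC min-concordance.

Suppose the $g_l'$ were isotopic through mean-convex psc metrics. By (S3), their doubles on $M\#\bar M$ would be isotopic. Consider the covering of the double associated with
$$\Gamma*\Gamma\to\Pi=\Gamma\times(\Gamma/A).$$
The class $w_2(M)$ is pulled back from $\Gamma/A$. So $w_2(M\#\bar M)$ is pulled back from $\Pi/A$, and the covering is admissible.

It arises by free 0-surgeries from three pieces: the manifold $\tilde M\times(\Gamma/A)$, copies of $\tilde M/A$, and spheres. The first piece has the parity of $g_l$. The components of the other two are permuted freely by $A$, so they contain no necks. By Theorem 5.2, the two doubles have parities 0 and 1, a contradiction. ∎
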